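\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\K{\mathcal{K}}

\begin{document}

\title[Rotating stars with a sharp edge]{An invariant cone approach to rotating stars:\\ from the Lane--Emden sphere to the sharp equatorial edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study steady solutions of the Euler--Poisson system describing a self-gravitating gas in rigid rotation. For pressure proportional to $\rho^\gamma$, $6/5<\gamma<3$, we construct a compact connected set of stars that joins the nonrotating one to a star for which centrifugal force and gravity balance at the equator. The latter has a sharp equatorial edge, as predicted by Roche and Jeans, and the angle of the edge lies strictly between $90^\circ$ and $120^\circ$. More general pressure laws, among them that of white dwarfs, are also covered. The proof takes place in an invariant convex cone of functions that are monotone in the latitude and convex in the squared distance from the axis.
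\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the free boundary problem
\begin{equation}\label{eq:main}
u=\Phi_{f(u)}+\frac{\omega^2}{2}\,r^2-c\quad\text{in } D:=\{u>0\}\subset\R^3,
\end{equation}
where $r:=(x_1^2+x_2^2)^{1/2}$, $z:=x_3$, $\omega\ge0$ and $c$ are constants, and
\[
\Phi_\rho(x):=\frac1{4\pi}\int_{\R^3}\frac{\rho(y)}{|x-y|}\,dy .
\]
It describes a self-gravitating gas that rotates rigidly about the $z$-axis with angular velocity $\omega$. The unknown $u$ is the enthalpy, $\rho=f(u)$ is the density and $P=\int_0^uf$ is the pressure. Differentiating \eqref{eq:main} gives the steady Euler--Poisson equation
\begin{equation}\label{eq:EP}
\nabla P=\rho\,\nabla\Big(\Phi_\rho+\frac{\omega^2}{2}r^2\Big).
\end{equation}
The polytropic law $P=\mathrm{const}\cdot\rho^\gamma$ corresponds to $f(s)=s^n$, with $n=1/(\gamma-1)$.

We call \emph{star} a solution $(u,\omega)$ of \eqref{eq:main} such that $u\ge0$ is continuous, has compact support and depends only on $(r,|z|)$, and $D$ is nonempty and connected. The stars we consider meet the plane $z=0$ in a disc of radius $R:=\sup_Dr$. We measure their rotation by the ratio between centrifugal force and gravity at the equator,
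\begin{equation}\label{eq:kappa}
\kappa:=\frac{\omega^2R}{-\partial_r\Phi_{f(u)}(R,0)} .
\end{equation}
Since $u(r,0)$ is positive for $r<R$ and vanishes at $r=R$, necessarily $\kappa\le1$. The value $\kappa=1$ is known as the break-up, or mass-shedding, limit.

It is an old question what becomes of the spherical Lane--Emden star as its rotation increases. In Roche's model, where all the mass is placed at the centre, one reaches $\kappa=1$; the surface then has an edge of $120^\circ$ along the equator, and the polar radius equals $2R/3$. Jeans \cite{Jeans} argued, by means of series expansions, that a sufficiently compressible gas also ends up in a figure with a sharp edge. This picture has been confirmed numerically \cite{James,Hachisu} and is standard in astrophysics, see \cite{Tassoul}. The limiting figure plays the role that the Stokes wave of greatest height \cite{AFT} has among water waves. To the best of our knowledge, its existence has not been proved for any value of $\gamma$.

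The rigorous existence theory follows three lines. The variational one starts with Auchmuty and Beals \cite{AB}. For rigid rotation, prescribed mass and $\gamma>4/3$, Li \cite{Li} obtained solutions for small $\omega$ and showed that there are none for large $\omega$, see also \cite{CL}. The perturbative one, due to Lichtenstein \cite{Lich}, yields slowly rotating stars, see \cite{Heilig,JM1,JM2,SW1}. Finally, Strauss and Wu \cite{SW2} constructed global continua for $6/5<\gamma<2$, $\gamma\ne4/3$, along which either the densities or the supports are unbounded. They require the angular velocity to decay with $r$, which rules out rigid rotation. The free boundary is studied in \cite{CF}, and its possible singularities are classified by Chanillo and Weiss \cite{CW}; these results do not say whether a singular star exists.

Our method is modelled on that of Boscaggin, Colasuonno, Noris and Sani \cite{BCNS}, which in turn develops \cite{ST,BNW,BCNW,CM}. These authors solve supercritical equations in an annulus by confining them to the convex cone of nonnegative, axially symmetric functions that decrease from the equator to the poles. Two facts make this work: the cone satisfies an estimate that is false in the whole space, and it is invariant under the solution operator, so that the constraint creates no spurious solutions. We follow the same scheme, with a fixed point theorem in place of nonsmooth critical point theory.

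For \eqref{eq:main}, the angular monotonicity of \cite{BCNS} keeps the gas inside the ball of radius $R$, and it also leads to the bound $120^\circ$. However, it does not prevent the star from opening a hole or from collapsing to a disc. We therefore ask in addition that $u$ be convex as a function of $r^2$. A condition of this kind was used for a one-dimensional fluid model by Huang, Qin, Wang and Wei \cite{HQWW}. We prove that it is invariant, and that it gives the missing estimate, by writing every horizontal slice of the density as a positive superposition of Maclaurin discs. For polytropes the outcome is the following.

\begin{theorem}\label{thm:poly}
Let $6/5<\gamma<3$, $f(s)=s^{1/(\gamma-1)}$ and $a>0$. There is a compact connected set of stars with $u(0)=a$, which contains the Lane--Emden star and on which $\kappa$ takes every value in $[0,1]$. Its elements with $\kappa<1$ have a boundary of class $C^2$. Those with $\kappa=1$ have a sharp edge along the equator, with interior angle strictly between $90^\circ$ and $120^\circ$, and their polar radius is less than $2R/3$.

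If $\gamma\neq4/3$, the total mass can be prescribed instead of $u(0)$.
\end{theorem}

Here and below, stars are given the topology of $L^\infty(\R^3)\times\R$. The bound $\gamma>6/5$ is optimal in our class, see Proposition \ref{prop:sharp}. The bound $\gamma<3$ comes from the method, and we leave the case $\gamma\ge3$ open. We do not claim that the connected set is a curve, nor do we discuss stability. The results for general pressure laws are stated in the next section.

\section{Statements of the main results}\label{sec:statements}

We fix the central enthalpy $a>0$ and assume that:
\begin{itemize}
\item[$(f_1)$] $f\in C([0,\infty))$, $f(0)=0$, and $f(s)>0$ for $s>0$;
\item[$(f_2)$] $f^{1/\nu}$ is convex for some $\nu\in(1/2,1)$;
\item[$(f_3)$] the equation $-\Delta W=f(W)$ has no solution $W\in C^2(\R^3)$ such that $0<W\le a=W(0)$.
\end{itemize}
By $(f_1)$ and $(f_2)$, $f$ is strictly increasing, locally $\nu$-H\"older continuous in $[0,\infty)$ and locally Lipschitz continuous in $(0,\infty)$. No upper bound is imposed on its growth at infinity.

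It is convenient to rescale the equatorial radius to $1$. Let $B$ be the open unit ball of $\R^3$. Let $X$ be the space of continuous functions on $\R^3$ that depend only on $(r,|z|)$ and vanish outside $B$, with the supremum norm. We write both $v(x)$ and $v(r,z)$. For $\rho\in X$ and $\kappa\in[0,1]$ we set
\[
M(\rho):=\int_{\R^3}\rho\,dx,\qquad g(\rho):=-\partial_r\Phi_\rho(1,0),
\]
\begin{equation}\label{eq:US}
U_\kappa[\rho]:=\Phi_\rho-\Phi_\rho(1,0)-\frac\kappa2\,g(\rho)(1-r^2),\qquad
S_\kappa\rho:=\chi_{\{r\le1\}}\big(U_\kappa[\rho]\big)_+ .
\end{equation}
We look for $\lambda>0$ and $v\in X$ such that
\begin{equation}\label{eq:fixed}
v=\lambda\,S_\kappa f(v),\qquad v(0)=a .
\end{equation}
Given such a pair, a solution of \eqref{eq:main} is obtained by setting
\begin{equation}\label{eq:scaling}
R:=\sqrt\lambda,\qquad u(x):=v(x/R),\qquad\omega^2:=\kappa\,g(f(v)),
\end{equation}
because $\Phi_{f(u)}(x)=\lambda\Phi_{f(v)}(x/R)$. The first theorem isolates the two properties of a cone that are needed to solve \eqref{eq:fixed}. It is the counterpart of \cite[Theorem 2.1]{BCNS}.

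\begin{theorem}\label{thm:abstract}
Let $f$ satisfy $(f_1)$--$(f_3)$. Let $K,K'\subset X$ be convex cones of nonnegative functions. Suppose that $K\ne\{0\}$ is closed, that every $v\in K$ attains its maximum at the origin, and that the following conditions hold.
\begin{itemize}
\item[(i)] \emph{Estimates:} there is $C_0>0$ such that, for every $\rho\in K'$,
\[
g(\rho)\ge0,\qquad \Phi_\rho(1,0)+g(\rho)\le C_0M(\rho),\qquad M(\rho)\le C_0\,U_1[\rho](0).
\]
\item[(ii)] \emph{Invariance:} $f(v)\in K'$ for every $v\in K$; moreover, for all $\rho\in K'$ and $\kappa\in[0,1]$,
\[
S_\kappa\rho\in K\qquad\text{and}\qquad U_\kappa[\rho](r,0)\ge0\ \text{ for }r\le1 .
\]
\end{itemize}
Then there is a compact connected set $\mathcal C\subset[0,1]\times(0,\infty)\times K$ of solutions $(\kappa,\lambda,v)$ of \eqref{eq:fixed} whose projection on the first factor is $[0,1]$.
\end{theorem}

The last inequality in (i) fails for general nonnegative densities, even for those that are monotone in the latitude: for a thin ring close to the equator, $U_1[\rho](0)$ is negative.

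To apply the theorem, we consider two conditions on a function $v(r,z)$:
\begin{itemize}
\item[(M)] for every $t>0$, $\theta\mapsto v(t\cos\theta,t\sin\theta)$ is nonincreasing in $[0,\pi/2]$;
\item[(C)] for every $z\in\R$, $\sigma\mapsto v(\sqrt\sigma,z)$ is convex in $[0,\infty)$.
\end{itemize}
Condition (M) is the one used in \cite{BCNW,BCNS}. With $\nu$ as in $(f_2)$, we define
\begin{equation}\label{eq:cones}
\begin{aligned}
\K&:=\{v\in X:\ v\ge0,\ v\text{ satisfies (M) and (C)}\},\\
\K'&:=\{w_1^\nu+\dots+w_k^\nu:\ k\ge1,\ w_1,\dots,w_k\in\K\}.
\end{aligned}
\end{equation}

\begin{theorem}\label{thm:existence}
Let $f$ satisfy $(f_1)$--$(f_3)$. There is a compact connected set $\mathcal S$ of stars, with $u(0)=a$ and $u(R\,\cdot)\in\K$, on which the ratio \eqref{eq:kappa} is continuous and takes every value in $[0,1]$.
\end{theorem}

The next theorem describes the shape of these stars.

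\begin{theorem}\label{thm:shape}
For every star in $\mathcal S$ we have $D=\{r<R,\ |z|<Z(r)\}$, where $Z\in C^2([0,R))$ is positive, nonincreasing, and tends to $0$ as $r\to R$. Moreover:
\begin{itemize}
\item[(a)] if $\kappa<1$, then $\partial D$ is a surface of class $C^2$;
\item[(b)] if $\kappa=1$, then $\partial D$ is of class $C^2$ away from the equator, and
\[
\lim_{r\to R}Z'(r)=-\tan\frac\alpha2\qquad\text{with}\quad\frac\pi2<\alpha<\frac{2\pi}3;
\]
\item[(c)] if $\kappa>0$, then $Z(0)<2R/(2+\kappa)$;
\item[(d)] if $\kappa=0$, then the star is the unique radial star with $u(0)=a$.
\end{itemize}
\end{theorem}

As we check in Remark \ref{rem:prototype}, these results apply for every $a>0$ to
\begin{equation}\label{eq:prototype}
f(s)=s^n\ \ \big(\tfrac12<n<5\big),\qquad f(s)=(s^2+2s)^{3/2},\qquad f(s)=\int_0^s(e^{s-t}-1)\sqrt t\,dt .
\end{equation}
Up to constants, the second is Chandrasekhar's law for white dwarfs. The third, which grows exponentially, is the law of King's model. For the remaining powers $n\ge5$ the cone contains no star.

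\begin{proposition}\label{prop:sharp}
If $f(s)=s^n$ with $n\ge5$, there is no star such that $u(R\,\cdot)\in\K$.
\end{proposition}

We prove Theorem \ref{thm:abstract} in Section \ref{sec:abstract}. In Section \ref{sec:application} we verify its assumptions for the cones \eqref{eq:cones} and deduce Theorem \ref{thm:existence}. Section \ref{sec:edge} contains the proofs of Theorem \ref{thm:shape}, Theorem \ref{thm:poly} and Proposition \ref{prop:sharp}. A representation formula for powers of convex functions is proved in the Appendix.

\section{Abstract result}\label{sec:abstract}

\subsection{Preliminaries}
For $\rho\in X$ we have $\Phi_\rho\in C^1(\R^3)$, $-\Delta\Phi_\rho=\rho$ in the sense of distributions, and
\begin{equation}\label{eq:C1}
\|\Phi_\rho\|_\infty+\|\nabla\Phi_\rho\|_\infty\le C\|\rho\|_\infty .
\end{equation}
If $\rho$ is H\"older continuous, then $\Phi_\rho\in C^2(\R^3)$. We will use the following parametric form of Schauder's theorem.

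\begin{theorem}[Browder \cite{Browder}]\label{thm:browder}
Let $E$ be a nonempty closed convex subset of a Banach space, and let $T:[0,1]\times E\to E$ be continuous with relatively compact image. Then $\{(\kappa,v):\ T(\kappa,v)=v\}$ contains a compact connected set that meets both $\{0\}\times E$ and $\{1\}\times E$.
\end{theorem}

In the rest of this section the assumptions of Theorem \ref{thm:abstract} are in force. The set
\[
K_a:=\{v\in K:\ v(0)=a\}
\]
is nonempty, closed and convex, and $0\le v\le a$ for $v\in K_a$. By (ii) and $(f_1)$, we can fix $\rho_0\in K'$ with $M(\rho_0)=1$. By (i),
\begin{equation}\label{eq:centre}
U_\kappa[\rho](0)\ge U_1[\rho](0)\ge M(\rho)/C_0\qquad\text{for all }\rho\in K',\ \kappa\in[0,1].
\end{equation}

\subsection{A priori bounds}
The mass of $f(v)$ need not be bounded away from zero on $K_a$. For this reason we consider the perturbed problem
\begin{equation}\label{eq:perturbed}
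v=\lambda\,S_\kappa\big(f(v)+\varepsilon\rho_0\big),\qquad v\in K_a,\quad\lambda>0,\quad\kappa\in[0,1].
\end{equation}
Its solutions are controlled by a blow-up argument of Gidas--Spruck type.

\begin{lemma}\label{lem:apriori}
There is $\varepsilon_0>0$ such that every solution of \eqref{eq:perturbed} with $0\le\varepsilon\le\varepsilon_0$ satisfies $M(f(v))\ge\varepsilon_0$.
\end{lemma}

\begin{proof}
We claim that there are $\varepsilon_1,\Lambda>0$ such that $\lambda\le\Lambda$ whenever $0\le\varepsilon\le\varepsilon_1$. If not, there are solutions $(\kappa_j,\lambda_j,v_j)$ with $\varepsilon_j\to0$ and $\lambda_j\to\infty$. Put
\[
\rho_j:=f(v_j)+\varepsilon_j\rho_0,\qquad V_j:=\lambda_jU_{\kappa_j}[\rho_j].
\]
Then $(V_j)_+=v_j$ in $B$ and $V_j(0)=a$, so \eqref{eq:centre} gives $\lambda_jM(\rho_j)\le C_0a$. By (i),
\[
\lambda_j\big(\Phi_{\rho_j}(1,0)+g(\rho_j)\big)\le C_0^2a .
\]
Hence $g(\rho_j)\to0$ and, since $\Phi_{\rho_j}\ge0$,
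\[
-C_0^2a\le V_j\le a\quad\text{in }B .
\]
In the ball of radius $\sqrt{\lambda_j}$, the function $W_j(x):=V_j(x/\sqrt{\lambda_j})$ solves
\[
-\Delta W_j=f\big((W_j)_+\big)+\varepsilon_j\rho_0\big(x/\sqrt{\lambda_j}\big)-2\kappa_jg(\rho_j).
\]
The last two terms tend to zero uniformly. By interior elliptic estimates, a subsequence converges in $C^1_{\rm loc}(\R^3)$ to a bounded function $W$ such that
\[
-\Delta W=f(W_+)\ \text{ in }\R^3,\qquad W\le a=W(0).
\]
Moreover $W\in C^2(\R^3)$, because $f$ is locally H\"older continuous. By (ii), $W\ge0$ on the plane $z=0$. Being bounded and superharmonic, $W$ is nonnegative in both half-spaces by the Phragm\'en--Lindel\"of principle. It is then positive by the strong maximum principle. This contradicts $(f_3)$ and proves the claim.

By the claim and \eqref{eq:C1}, all solutions $v$ with $\varepsilon\le\varepsilon_1$ have a common Lipschitz constant $L$. Thus $v\ge a/2$ for $|x|\le a/(2L)$, and $M(f(v))\ge m_0$ for some $m_0>0$ independent of $v$. We take $\varepsilon_0:=\min\{\varepsilon_1,m_0\}$.
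\end{proof}

\subsection{Proof of Theorem \ref{thm:abstract}}
For $(\kappa,v)\in[0,1]\times K_a$ define
\[
\rho_v:=f(v)+\big(\varepsilon_0-M(f(v))\big)_+\,\rho_0,
\]
\[
\lambda(\kappa,v):=\frac{a}{U_\kappa[\rho_v](0)},\qquad
T(\kappa,v):=\lambda(\kappa,v)\,S_\kappa\rho_v .
\]
We have $\rho_v\in K'$ and $M(\rho_v)\ge\varepsilon_0$, so $0<\lambda(\kappa,v)\le C_0a/\varepsilon_0$ by \eqref{eq:centre}. By (ii), $T$ takes values in $K_a$. The map $v\mapsto\rho_v$ is continuous and bounded from $K_a$ to $X$. Hence, by \eqref{eq:C1}, $\lambda$ and $T$ are continuous and the functions $T(\kappa,v)$ have a common Lipschitz constant. By the Arzel\`a--Ascoli theorem, the image of $T$ is relatively compact.

Theorem \ref{thm:browder} provides a compact connected set of fixed points on which $\kappa$ takes the values $0$ and $1$, and therefore all values in between. A fixed point solves \eqref{eq:perturbed} with $\varepsilon=(\varepsilon_0-M(f(v)))_+\le\varepsilon_0$. Lemma \ref{lem:apriori} then forces $\varepsilon=0$, so \eqref{eq:fixed} holds. The image of this set under $(\kappa,v)\mapsto(\kappa,\lambda(\kappa,v),v)$ is the required $\mathcal C$. \qed

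\section{Application}\label{sec:application}

We now take $K=\K$ and $K'=\K'$. Both are convex cones, $\K$ is closed, and $(1-|x|^2)_+\in\K$. A nonnegative convex function of $\sigma$ that vanishes for $\sigma\ge1$ is nonincreasing, so every $v\in\K$ is nonincreasing in $r$. It is also nonincreasing in $|z|$. Indeed, if $0\le z<\bar z$, then (M) gives
\[
v(r,\bar z)\le v\big((r^2+\bar z^2-z^2)^{1/2},z\big)\le v(r,z).
\]
In particular $v$ attains its maximum at the origin. The elements of $\K'$ inherit (M) and the monotonicity in $|z|$, although they need not satisfy (C).

\subsection{Monotonicity of the potential}
Let
\[
Q:=\{x_1>0,\ x_3>0\},\qquad H:=\{x_3>0\},\qquad\mathcal L:=x_3\partial_1-x_1\partial_3 .
\]
The operator $\mathcal L$ commutes with $\Delta$. On axially symmetric functions in $Q$ it acts as $-(x_1/r)\,\partial_\theta$, where $\theta$ is the latitude.

\begin{lemma}\label{lem:monotone}
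Let $\rho\in\K'\setminus\{0\}$ and $\Phi:=\Phi_\rho$. Then $\partial_z\Phi<0$ in $H$, and either $\Phi$ is radial or $\mathcal L\Phi>0$ in $Q$. In particular, $\Phi$ satisfies {\rm(M)}. If $\Phi\in C^2(\R^3)$ is not radial, then
\begin{equation}\label{eq:hopf}
\partial_r\Phi(r,0)-r\,\partial_{zz}\Phi(r,0)>0\qquad\text{for every }r>0 .
\end{equation}
\end{lemma}

\begin{proof}
The function $\mathcal L\Phi$ is continuous, vanishes on $\partial Q$ by symmetry, and tends to $0$ at infinity. By (M), $-\Delta(\mathcal L\Phi)=\mathcal L\rho\ge0$ in $Q$ in the sense of distributions. By the maximum principle, either $\mathcal L\Phi\equiv0$, in which case $\Phi$ is radial, or $\mathcal L\Phi>0$ in $Q$. In the second case, Hopf's lemma at the point $(r,0,0)$ gives $\partial_3(\mathcal L\Phi)>0$, which is \eqref{eq:hopf}.

In the same way, $-\partial_z\Phi$ is superharmonic in $H$ and vanishes on $\partial H$ and at infinity. It is not identically zero, since $\Phi$ is positive and tends to $0$ at infinity. Hence it is positive in $H$.
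\end{proof}

\subsection{Estimates for $\K'$}
The Maclaurin disc of radius $\sqrt b$ is the surface density $(b-r^2)_+^{1/2}$ on the plane $z=0$. Its mass is $\frac{2\pi}3b^{3/2}$, and we denote its potential by $\Psi_b$.

The classical formula for the potential of a homogeneous ellipsoid $E$ with semiaxes $a_1,a_2,a_3$, see \cite[Chapter 3]{Chandra}, can be written for all $x\in\R^3$ as
\[
\int_E\frac{dy}{|x-y|}=\pi a_1a_2a_3\int_0^\infty\Big(1-\sum_{i=1}^3\frac{x_i^2}{a_i^2+s}\Big)_+\ \prod_{i=1}^3(a_i^2+s)^{-1/2}\,ds .
\]
Take $a_1=a_2=\sqrt b$ and $a_3=\delta\sqrt b$, divide by $8\pi\delta$, and let $\delta\to0$. By dominated convergence,
\begin{equation}\label{eq:disc}
\Psi_b(r,z)=\frac{b^{3/2}}8\int_0^\infty\frac{\big(h(s)-r^2\big)_+}{(b+s)^2\sqrt s}\,ds,\qquad h(s):=(b+s)\Big(1-\frac{z^2}s\Big).
\end{equation}
For a function $\psi(\sigma)$ we set $\mathrm d^2\psi:=\psi(0)-2\psi(1/2)+\psi(1)$. This quantity is nonnegative when $\psi$ is convex.

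\begin{lemma}\label{lem:disc}
There are absolute constants $C_1,c_1>0$ with the following property. For $0<b\le1$ and $|z|\le1$, the function $\psi(\sigma):=\Psi_b(\sqrt\sigma,z)$ satisfies
\[
\psi(1/2)\le C_1b^{3/2},\qquad\text{and}\qquad\mathrm d^2\psi\ge c_1b^{3/2}\quad\text{if }b\le1/2 .
\]
Moreover, $\Psi_b$ satisfies {\rm(C)}.
\end{lemma}

\begin{proof}
Condition (C) holds because the integrand in \eqref{eq:disc} is convex in $r^2$. For $r^2=1/2$ the integrand vanishes unless $b+s\ge1/2$. Since $h(s)\le b+s$, it is at most $s^{-1/2}/\max\{1/2,s\}$. This gives the first inequality.

Now let $b\le1/2$. We have $h(1/8)\le5/8$ and $h(2)\ge1$, while
\[
0<h'(s)=1+bz^2/s^2\le33\qquad\text{for }s\in[1/8,2].
\]
Hence $5/8\le h\le3/4$ on a subinterval of $[1/8,2]$ of length at least $1/264$. On this subinterval $(b+s)^2\sqrt s\le9$, and $\mathrm d^2$ applied to $\sigma\mapsto(h(s)-\sigma)_+$ equals $1-h(s)\ge1/4$. The other values of $s$ give a nonnegative contribution, and the second inequality follows.
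\end{proof}

\begin{proposition}\label{prop:estimates}
For every $\rho\in\K'\setminus\{0\}$, the potential $\Phi_\rho$ satisfies {\rm(C)} and $\partial_r\Phi_\rho(r,0)<0$ for $r>0$. Moreover, assumption {\rm(i)} of Theorem \ref{thm:abstract} holds, with $C_0$ depending only on $\nu$.
\end{proposition}

\begin{proof}
Fix $\zeta\in[-1,1]$ and apply Proposition \ref{prop:abel} to each summand of $\rho(\sqrt\sigma,\zeta)$. We obtain a positive measure $\mu_\zeta$ on $(0,1]$ such that
\[
\rho(r,\zeta)=\int(b-r^2)_+^{1/2}\,d\mu_\zeta(b)\quad\text{for }r>0,\qquad
\int_{(0,1/2]}b^{3/2}d\mu_\zeta\ge\eta\int b^{3/2}d\mu_\zeta ,
\]
where $\eta=\eta(\nu)>0$. By Tonelli's theorem, this slice has mass and potential
\[
M^\zeta=\frac{2\pi}3\int b^{3/2}d\mu_\zeta(b),\qquad\Phi^\zeta(r,z)=\int\Psi_b(r,z-\zeta)\,d\mu_\zeta(b).
\]
Both are finite, since $\rho$ is bounded. By Lemma \ref{lem:disc}, $\Phi^\zeta$ satisfies (C), and $\phi^\zeta(\sigma):=\Phi^\zeta(\sqrt\sigma,0)$ satisfies
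\[
\phi^\zeta(1/2)\le C_2M^\zeta,\qquad\mathrm d^2\phi^\zeta\ge c_2M^\zeta,
\]
with $C_2:=3C_1/(2\pi)$ and $c_2:=3\eta c_1/(2\pi)$. These properties no longer involve $\mu_\zeta$, and we integrate them over $\zeta\in[-1,1]$. It follows that $\Phi_\rho$ satisfies (C), and that $\phi(\sigma):=\Phi_\rho(\sqrt\sigma,0)$ satisfies
\[
\phi(1/2)\le C_2M(\rho),\qquad\mathrm d^2\phi\ge c_2M(\rho).
\]

The function $\phi$ is convex, positive, and tends to $0$ at infinity, so $\phi'<0$ in $(0,\infty)$. In particular $g(\rho)=-2\phi'(1)>0$. Convexity also gives $-\phi'(1)\le2\big(\phi(1/2)-\phi(1)\big)$. Therefore
\begin{gather*}
\Phi_\rho(1,0)+g(\rho)=\phi(1)-2\phi'(1)\le4\phi(1/2)\le4C_2M(\rho),\\
U_1[\rho](0)=\phi(0)-\phi(1)+\phi'(1)\ge\mathrm d^2\phi\ge c_2M(\rho).\qedhere
\end{gather*}
\end{proof}

\subsection{Invariance}

\begin{proposition}\label{prop:invariance}
The cones $\K$ and $\K'$ satisfy assumption {\rm(ii)} of Theorem \ref{thm:abstract}.
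\end{proposition}

\begin{proof}
Let $v\in\K$. The function $f^{1/\nu}$ is convex, increasing, and vanishes at $0$. Hence $f(v)^{1/\nu}\in\K$, and so $f(v)\in\K'$.

Let now $\rho\in\K'\setminus\{0\}$, $\kappa\in[0,1]$, $U:=U_\kappa[\rho]$, and let $\phi$ be as in the previous proof. Since $\phi$ is convex and $\phi'(1)<0$, for $\sigma\le1$ we have
\[
U(\sqrt\sigma,0)=\phi(\sigma)-\phi(1)+\kappa\phi'(1)(1-\sigma)\ge\phi(\sigma)-\phi(1)-\phi'(1)(\sigma-1)\ge0 .
\]
If $|x|\ge1$, Lemma \ref{lem:monotone} and Proposition \ref{prop:estimates} give
\[
\Phi_\rho(x)\le\Phi_\rho(|x|,0)\le\Phi_\rho(1,0).
\]
Consequently
\begin{equation}\label{eq:outside}
U\le0\qquad\text{in }\{r\le1\}\setminus B .
\end{equation}
Thus $S_\kappa\rho=\chi_BU_+$, and this function belongs to $X$. It satisfies (M), because both $\Phi_\rho$ and $r^2$ do and $g(\rho)>0$.

Finally, fix $z$. The function $\sigma\mapsto U(\sqrt\sigma,z)$ is convex, as it differs from $\Phi_\rho(\sqrt\sigma,z)$ by an affine function. Its positive part is convex in $[0,1]$ and vanishes at $\sigma=1$ by \eqref{eq:outside}. It is therefore nonincreasing in $[0,1]$, and its extension by zero to $[0,\infty)$ is convex. Hence $S_\kappa\rho$ satisfies (C).
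\end{proof}

\subsection{End of the proof of Theorem \ref{thm:existence}}\label{subsec:end}
By Propositions \ref{prop:estimates} and \ref{prop:invariance}, Theorem \ref{thm:abstract} applies. Let $\mathcal S$ be the image of $\mathcal C$ under the continuous map \eqref{eq:scaling}. It remains to show that $D$ is connected and that $\sqrt\lambda$ is indeed its equatorial radius.

For $(\kappa,\lambda,v)\in\mathcal C$ we write
\begin{equation}\label{eq:notation}
\rho:=f(v),\qquad\Phi:=\Phi_\rho,\qquad U:=U_\kappa[\rho],\qquad g:=g(\rho)>0 .
\end{equation}
Since $v$ is Lipschitz continuous, $\rho$ is H\"older continuous and $U\in C^2(\R^3)$. We have
\begin{equation}\label{eq:equator}
\Delta U=2\kappa g-\rho,\qquad U(1,0)=0,\qquad\partial_rU(1,0)=-(1-\kappa)g .
\end{equation}
If $\kappa<1$, it follows that $U(r,0)>0$ for $r<1$ close to $1$. If $\kappa=1$, then $\partial_rU(1,0)=\rho(1,0)=0$, and $\partial_{zz}\Phi(1,0)\le0$ by Lemma \ref{lem:monotone}. Hence
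\begin{equation}\label{eq:Urr}
\partial_{rr}U(1,0)=2g-\partial_{zz}\Phi(1,0)>0,
\end{equation}
and the same conclusion holds. Since $v$ is nonincreasing in $r$, we obtain
\begin{equation}\label{eq:positive}
v(r,0)>0\qquad\text{for all }r<1 .
\end{equation}
As $v$ is also nonincreasing in $|z|$, the set $\{v>0\}$ is connected, and its equatorial radius is $1$. Thus $(u,\omega)$ is a star with equatorial radius $R=\sqrt\lambda$. Since $-\partial_r\Phi_{f(u)}(R,0)=Rg$, the ratio \eqref{eq:kappa} equals the parameter $\kappa$. In particular the map $\mathcal C\to\mathcal S$ is injective, hence a homeomorphism, and $\kappa$ is continuous on $\mathcal S$. \qed

\begin{remark}\label{rem:prototype}
The functions in \eqref{eq:prototype} clearly satisfy $(f_1)$. For $f(s)=s^n$, $(f_2)$ holds with any $\nu\in(1/2,\min\{n,1\})$. The other two are convex and increasing, so they satisfy $(f_2)$ with any $\nu\in(1/2,1)$.

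As for $(f_3)$, recall that for $k>0$ the inequality $-\Delta W\ge kW^3$ has no positive classical solution in $\R^3$, see \cite[Theorem 8.4]{QS}. Hence $(f_3)$ holds whenever $\liminf_{s\to0}f(s)/s^3>0$. This covers the powers $n\le3$ and the other two laws, which behave like $s^{3/2}$ and $s^{5/2}$ near $0$. For $3<n<5$ we use the theorem of Gidas and Spruck \cite{GS}: if $1<n<5$, the equation $-\Delta W=W^n$ has no positive classical solution in $\R^3$.
\end{remark}

\section{The sharp edge at break-up}\label{sec:edge}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
We rescale to $R=1$, so that $D=\{v>0\}$, and use the notation \eqref{eq:notation}. By Lemma \ref{lem:monotone}, $\partial_zU<0$ for $z>0$. Together with \eqref{eq:outside} and \eqref{eq:positive}, this shows that for each $r<1$ the function $U(r,\cdot)$ has exactly one positive zero $Z(r)$, that $Z(r)\le\sqrt{1-r^2}$, and that
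\[
D=\{r<1,\ |z|<Z(r)\}.
\]
The function $Z$ is nonincreasing, because $v$ is nonincreasing in $r$. By the implicit function theorem, $Z$ is of class $C^2$, and $\partial D$ is a $C^2$ surface away from the equator, the poles included.

We also note that $\Phi$ is not radial when $\kappa>0$. Otherwise $\rho=-\Delta\Phi$ would be radial, and so would $v=f^{-1}(\rho)$. This is impossible, since $v/\lambda-\Phi-\kappa gr^2/2$ is constant near the origin.

\smallskip
\noindent(a) By \eqref{eq:equator}, $\partial_rU<0$ near the equator, and $U(1,z)\le0$ by \eqref{eq:outside}. Hence $D$ coincides with $\{U>0\}$ in a neighbourhood of the equator, and the implicit function theorem applies there too.

\smallskip
\noindent(b) Now $\nabla U(1,0)=0$, and $\partial_{rz}U(1,0)=0$ by symmetry. Let $A:=-\partial_{zz}\Phi(1,0)$. By \eqref{eq:hopf} with $r=1$, we have $A>g>0$. By \eqref{eq:Urr} and Taylor's formula,
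\[
0=2U(r,Z(r))=(A+2g)(1-r)^2-AZ(r)^2+o\big((1-r)^2+Z(r)^2\big)\quad\text{as }r\to1 .
\]
Therefore $Z(r)/(1-r)\to\tau:=(1+2g/A)^{1/2}$, and
\[
Z'(r)=-\frac{\partial_rU}{\partial_zU}\big(r,Z(r)\big)=-\frac{(A+2g)(1-r)+o(1-r)}{AZ(r)+o(1-r)}\ \longrightarrow\ -\tau .
\]
Since $A>g>0$, we have $1<\tau<\sqrt3$. Thus $\alpha:=2\arctan\tau$ lies in $(\pi/2,2\pi/3)$.

\smallskip
\noindent(c) Let $m:=M(\rho)/(4\pi)$. By Newton's theorem, the mean of $\Phi$ over the sphere $|x|=t$ is at most $m/t$, with equality for $t\ge1$. Since $\Phi$ is strictly decreasing in the latitude by Lemma \ref{lem:monotone},
\[
\Phi(0,Z(0))<\frac m{Z(0)},\qquad\Phi(1,0)>m .
\]
For $r\ge1$ and $z=0$, the equation $\Delta\Phi=0$ and \eqref{eq:hopf} give
\[
\partial_r(r^2\partial_r\Phi)=r\,(\partial_r\Phi-r\,\partial_{zz}\Phi)>0 .
\]
As $r^2\partial_r\Phi(r,0)\to-m$ for $r\to\infty$, we get $g>m$. Now $U(0,Z(0))=0$ yields
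\[
\frac m{Z(0)}>\Phi(0,Z(0))=\Phi(1,0)+\frac\kappa2\,g>m\Big(1+\frac\kappa2\Big).
\]

\smallskip
\noindent(d) The spherical symmetry of nonrotating stars is classical. We include a short proof, since $f$ need not be Lipschitz continuous at $0$. Let $V:=\lambda f'(v)\chi_D\ge0$, where $f'$ is the right derivative. The function $f'$ is integrable in $(0,a)$ and bounded on compact subsets of $(0,a]$, and $\nabla U\ne0$ on $\partial D$. Hence $V\in L^1(\R^3)$ by the coarea formula. Since $\kappa=0$, the chain rule applied to $f(\max\{v,\delta\})$ gives, as $\delta\to0$,
\[
\rho\in W^{1,1}(\R^3),\qquad\nabla\rho=V\,\nabla\Phi .
\]
It follows that the bounded functions $p:=\mathcal L\Phi$ and $q:=-\partial_z\Phi$ are the Newtonian potentials of $Vp$ and $Vq$. By Lemma \ref{lem:monotone}, $p\ge0$ in $Q$ and $q>0$ in $H$.

Let $G_Q$ and $G_H$ be the Dirichlet Green functions of $Q$ and $H$, so that $0<G_Q\le G_H$ in $Q\times Q$. The function $p$ is odd in $x_1$ and in $x_3$, while $q$ is even in $x_1$ and odd in $x_3$. By the method of images, for a.e.\ $x\in Q$,
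\begin{gather*}
p(x)=\int_QG_Q(x,y)\,(Vp)(y)\,dy,\\
q(x)=\int_HG_H(x,y)\,(Vq)(y)\,dy>\int_QG_Q(x,y)\,(Vq)(y)\,dy .
\end{gather*}
The inequality is strict because $Vq$ does not vanish a.e.\ in $H\setminus Q$. Suppose that $Vp\not\equiv0$. Multiplying the inequality by $Vp$, integrating over $Q$ and using the symmetry of $G_Q$, we get $\int_QVpq>\int_QVpq$. This is absurd, as the integral is finite. Hence $p\equiv0$, and $\Phi$ and $u$ are radial.

Finally, any radial star has $\omega=0$ by \eqref{eq:main}. If $u(0)=a$, then $u$, as a function of $t=|x|$, solves
\[
u''+\frac2t\,u'+f(u)=0,\qquad u(0)=a,\quad u'(0)=0
\]
up to its first zero, and vanishes afterwards. This determines $u$, because $f$ is locally Lipschitz continuous in $(0,\infty)$.
\end{proof}

We conclude with the polytropic case.

\begin{proof}[Proof of Theorem \ref{thm:poly}]
The range $6/5<\gamma<3$ corresponds to $1/2<n<5$. The first part thus follows from Remark \ref{rem:prototype} and Theorems \ref{thm:existence} and \ref{thm:shape}.

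If $(u,\omega)$ is a star, so is $\big(t^2u(t^{n-1}\cdot),\,t^n\omega\big)$ for every $t>0$. This transformation preserves $\kappa$, dilates $D$, and multiplies the mass by $t^{3-n}$. If $n\ne3$, that is $\gamma\ne4/3$, each element of $\mathcal S$ is brought to a prescribed mass by a unique $t$, which depends continuously on the element.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Suppose that $(u,\omega)$ is such a star. Let $\rho:=u^n$, let $M$ be its mass, and set
\[
\Pi:=\int\frac{u^{n+1}}{n+1}\,dx,\qquad\mathcal W:=\int\rho\,\Phi_\rho\,dx,\qquad I:=\int\rho\,r^2\,dx .
\]
Taking the scalar product of \eqref{eq:EP} with $x$ and integrating gives the virial identity $\mathcal W=6\Pi+2\omega^2I$. Multiplying \eqref{eq:main} by $\rho$ and integrating gives $(n+1)\Pi=\mathcal W+\frac12\omega^2I-cM$. Hence
\begin{equation}\label{eq:virial}
(n-5)\Pi=\tfrac52\,\omega^2I-cM .
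\end{equation}
Evaluating \eqref{eq:main} at the equator, we find $c>\omega^2R^2/2$.

By (C), for each $z$ the quotient $u(R\sqrt\sigma,z)/(1-\sigma)$ is nonincreasing in $\sigma\in[0,1)$. By Chebyshev's integral inequality, the mean of $\sigma$ with respect to $\rho(R\sqrt\sigma,z)\,d\sigma$ does not exceed its mean with respect to $(1-\sigma)^n\,d\sigma$, which is $1/(n+2)$. Thus $I\le R^2M/7$, and the right-hand side of \eqref{eq:virial} is negative. This contradicts $n\ge5$.
\end{proof}

\appendix
\section{}

\begin{proposition}\label{prop:abel}
For every $\nu\in(1/2,1)$ there is $\eta>0$ with the following property. Let $w\ge0$ be continuous and convex in $[0,\infty)$, with $w=0$ in $[1,\infty)$. Then there is a positive Borel measure $\mu$ on $(0,1]$ such that
\[
w(\sigma)^\nu=\int(b-\sigma)_+^{1/2}\,d\mu(b)\quad\text{for all }\sigma>0,\qquad
\int_{(0,1/2]}b^{3/2}\,d\mu\ge\eta\int b^{3/2}\,d\mu .
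\]
\end{proposition}

\begin{proof}
We may assume that $w\not\equiv0$. Let $\sigma_0\in(0,1]$ be the first zero of $w$. Then $w$ is strictly decreasing in $[0,\sigma_0]$ and vanishes in $[\sigma_0,\infty)$. The function $p:=w^\nu$ is continuous and monotone in $[0,\sigma_0]$ and locally Lipschitz continuous in the interior, so it is absolutely continuous. Consider the Abel transform
\[
k(t):=\int_t^{\sigma_0}\frac{-p'(s)}{(s-t)^\nu}\,ds\quad\text{for }0<t<\sigma_0,\qquad k(t):=0\quad\text{for }t\ge\sigma_0 .
\]
For $t<\sigma_0$ and $y\in(0,1)$, define $s=s(t,y)\in(t,\sigma_0)$ by $w(s)=y\,w(t)$. This change of variable gives
\[
k(t)=\nu\int_0^1y^{\nu-1}(1-y)^{-\nu}\left(\frac{w(t)-w(s(t,y))}{s(t,y)-t}\right)^{\nu}dy .
\]
The quotient in parentheses is the absolute value of the slope of a chord of $w$. It is at most $|w'(t^+)|$, which is finite for $t>0$. As $t$ increases with $y$ fixed, both ends of the chord move to the right, so by convexity the quotient does not increase. Hence $k$ is finite, nonnegative and nonincreasing in $(0,\infty)$. There is thus a positive measure $\mu_0$ on $(0,1]$ such that $k(t)=\mu_0((t,1])$ for a.e.\ $t\in(0,1)$.

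For $0<\sigma<1$, two applications of Tonelli's theorem give
\begin{equation}\label{eq:abel}
\frac{\pi}{\sin\pi\nu}\,p(\sigma)=\int_\sigma^1(t-\sigma)^{\nu-1}k(t)\,dt=\frac1\nu\int(\beta-\sigma)_+^\nu\,d\mu_0(\beta).
\end{equation}
For $\sigma\ge1$ the first and the last term vanish. Since $\nu>1/2$, there is $c_\nu>0$ such that
\begin{equation}\label{eq:beta}
(\beta-\sigma)_+^\nu=c_\nu\int_0^\beta(b-\sigma)_+^{1/2}(\beta-b)^{\nu-3/2}\,db .
\end{equation}
Inserting \eqref{eq:beta} into \eqref{eq:abel}, we obtain the required representation, in which $\mu$ is a positive superposition of the measures $\chi_{(0,\beta)}(b)(\beta-b)^{\nu-3/2}\,db$, with $0<\beta\le1$. By scaling, the ratio
\[
\eta:=\frac{\int_0^{\beta/2}b^{3/2}(\beta-b)^{\nu-3/2}\,db}{\int_0^{\beta}b^{3/2}(\beta-b)^{\nu-3/2}\,db}>0
\]
does not depend on $\beta$. Since $\beta/2\le1/2$, each of these measures satisfies the inequality in the statement, and so does $\mu$.
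\end{proof}

\end{document}
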